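\documentclass[a4paper,12pt]{article}
\usepackage[margin=25truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\SQ}{\mathsf{Q}}
\newcommand{\SL}{\mathsf{L}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bQG}{\mathbf{Q}_{G}}
\newcommand{\vpi}{\varpi}
\newcommand{\af}{\mathrm{af}}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}_{q}}
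\DeclareMathOperator{\Fus}{Fus}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ext}{Ext}
\newenvironment{enu}{\begin{enumerate}[label=\textup{(\arabic*)}]}{\end{enumerate}}

\title{Level-restricted fermionic formulas and a Borel-type presentation of fusion rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the level-restricted fermionic formula for all untwisted affine types. We deduce a presentation of every fusion ring over the integers, its complete intersection property, and the Kuniba--Nakanishi--Suzuki conjecture on quantum dimensions.
\end{abstract}

\section{Introduction}
Let $G$ be a simply-connected simple complex algebraic group of rank $r$, with representation ring $R(G)$, and fix an integer $\ell \ge 1$. The \emph{fusion ring}, or Verlinde ring, of level $\ell$ is a quotient
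\[
\Fus_{\ell} = R(G)/I_{\ell}
\]
whose structure constants are dimensions of spaces of conformal blocks. The irreducible characters $\chi_{\lambda}$ with $\lambda$ of level at most $\ell$ form a basis of it. The whole ring is determined by the functional $\phi_{\ell}$ that extracts the coefficient of $\chi_{0} = 1$.

The ring $R(G)$ contains a second distinguished family, the characters $F_{a,j}$ of the Kirillov--Reshetikhin (KR) modules, where $a$ is a Dynkin node and $j \ge 0$. The multiplicity of $\chi_{\lambda}$ in a product $F^{\nu} = \prod F_{a,j}^{\nu_{a,j}}$ is the value at $q=1$ of the \emph{fermionic form} $M(\nu,\lambda;q)$, a sum of products of Gaussian binomial coefficients over configurations of ``strings''. Put $t_{a} = 2/(\alpha_{a},\alpha_{a})$, where long roots have square length $2$. Keeping only the strings of color $a$ whose length is at most $t_{a}\ell$ gives the \emph{level-restricted} form $M_{\ell}(\nu,\lambda;q)$.

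We are concerned with three problems. The first is the level-restricted half of the $X=M$ conjecture of Hatayama--Kuniba--Okado--Takagi--Yamada \cite[\S3]{HKOTY}, which says that $M_{\ell}(\nu,0;q)$ counts level-restricted paths by their energy. At $q=1$ it amounts to a formula without signs for $\phi_{\ell}(F^{\nu})$. The unrestricted half is known for fusion products in all untwisted types \cite{AK,DK1} and for crystals in all nonexceptional types \cite{OSS}. The restricted half was proved in type $A$ by Schilling--Shimozono \cite{SS}. We know of no proof at arbitrary level in any other type.

The second problem, which goes back to Gepner \cite{Ge}, is to find generators of $I_{\ell}$ and to decide whether $r$ of them suffice over $\BZ$. They do in types $A$ and $C$ (see \cite{BR}) and in rank $2$ \cite{An}. Douglas \cite{Do1,Do2} found generating sets for all $G$ whose size is bounded independently of $\ell$, but exceeds $r$ in general; see also \cite{BK,AS}.

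The third is the conjecture of Kirillov \cite{Ki} and Kuniba--Nakanishi--Suzuki \cite[Conjecture~14.2]{KNS} on the quantum dimensions of the $F_{a,j}$. It was proved in the classical types by Lee \cite{Le} and in type $E_{6}$ by Gleitz \cite{Gl}. To our knowledge, only parts of it were known in the remaining types.

Our results are as follows.

\begin{ithm}[= Theorem~\ref{thm:main} and Corollary~\ref{cor:XM}]
Suppose that $\nu_{a,j}=0$ for $j>t_{a}\ell$. For every $G$, the form $M_{\ell}(\nu,0;q)$ equals the alternating sum of the forms $M(\nu,\lambda;q)$ over the affine Weyl group at level $\ell$. In particular, $\phi_{\ell}(F^{\nu}) = M_{\ell}(\nu,0;1)$. For $G$ of classical type, the level-restricted $X=M$ conjecture holds.
\end{ithm}

\begin{ithm}[= Theorem~\ref{thm:presentation}]
For every $G$ and $\ell$, the ideal $I_{\ell}$ is generated by
\[
F_{a,\,t_{a}\ell+1} \quad (1 \le a \le r) \qquad \text{and} \qquad \prod_{a=1}^{r} F_{a,\,t_{a}\ell}^{2} - 1 .
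\]
Moreover, $\Fus_{\ell}$ is a complete intersection over $\BZ$.
\end{ithm}

\begin{ithm}[= Theorem~\ref{thm:KNS}]
The Kuniba--Nakanishi--Suzuki conjecture holds for every $G$ and $\ell$.
\end{ithm}

Let us state the limits of these results. In the exceptional types we prove the first theorem in its form as an alternating sum. Its crystal form there requires the existence of KR crystals and certain of their properties (see Appendix~\ref{sec:crystal}), which we do not address. Twisted affine types are not considered. The $r+1$ generators of $I_{\ell}$ are explicit, but the reduction to $r$ generators is an existence statement.

The plan of the proof loosely resembles that of Kouno--Naito \cite{KN}, who presented the equivariant quantum $K$-ring of flag manifolds of type $C$ in three steps. They move to the semi-infinite flag manifold $\bQG$, where classes are expressed through line bundles and translation operators. There they prove one base relation and obtain the others from it by applying Demazure operators. A Nakayama-type argument then shows that no relation is missing.

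For fusion rings, our base relation is the first theorem for the characters of line bundles on $\bQG$, and it comes from a limit of Demazure characters. We spread it to all products of KR characters by operators built from line bundles and translations. The factor ``one minus a translation'', which in \cite{KN} distinguishes line bundles on $G/B$ from those on $\bQG$, is what makes these operators preserve the dominant cone. A unitriangularity argument then shows that our relations are complete, and lifting generators from $I_{\ell}/I_{\ell}^{2}$ gives the complete intersection property. Only the characters of line bundles on $\bQG$ enter the proofs.

Two ingredients are known in substance. Proposition~\ref{prop:spinon} is a spinon character formula, and the limit of fermionic forms behind it appears in \cite[\S5]{HKOTY}; such expansions are studied representation-theoretically in \cite{KL}. Proposition~\ref{prop:constant} is a form of the constant term identity of Di Francesco--Kedem \cite{DK1,DK3} and Lin \cite{Lin}. We prove both in the form that we need. The new step is to combine them: the second shows that $M_{\ell}$ is a linear functional of the graded character, and the first identifies this functional.

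Section~\ref{sec:setting} contains the notation, and Section~\ref{sec:main} the precise statements. Section~\ref{sec:semi} collects the facts on line bundles and constructs the operators. The fermionic formula is proved in Section~\ref{sec:key}, the presentation in Section~\ref{sec:Borel}, and the theorem on quantum dimensions in Section~\ref{sec:qdim}. Two auxiliary proofs are given in the appendices.

\section{Basic setting} \label{sec:setting}

\subsection{Notation for root systems}
Let $\fg$ be the Lie algebra of $G$ and $I=\{1,\ldots,r\}$. We write $\alpha_{a}$, $\vpi_{a}$ ($a \in I$) for the simple roots and the fundamental weights, $\Delta$ for the set of roots, $P \supset P^{+}$ for the weights and the dominant weights, and $W$ for the Weyl group. Weights are ordered by dominance. Let $\theta$ be the highest root, $\rho=\sum_{a}\vpi_{a}$, and $h^{\vee}$ the dual Coxeter number. We identify coweights with weights by the invariant form with $(\theta,\theta)=2$, and set
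\[
t_{a}=\frac{2}{(\alpha_{a},\alpha_{a})}, \quad \alpha_{a}^{\vee}=t_{a}\alpha_{a}, \quad \vpi_{a}^{\vee}=t_{a}\vpi_{a}, \quad C_{ab}=(\alpha_{a}^{\vee},\alpha_{b}), \quad K_{a}=t_{a}\ell .
\]
Thus $\alpha_{a}^{\vee}=\sum_{b}C_{ab}\vpi_{b}^{\vee}$. The coroot and coweight lattices are $Q^{\vee}\subset P^{\vee}$. For $\eta \in P$, we put $\eta_{a}=(\eta,\alpha_{a}^{\vee})$.

For the untwisted affine Lie algebra of $\fg$, let $\Lambda_{0}$ be the basic weight, $\delta$ the null root, $\widehat{\rho}$ the Weyl vector, and $W_{\af}$ the Weyl group. We set $q=e^{-\delta}$. For $w \in W_{\af}$, write
\[
w(\ell\Lambda_{0}+\widehat{\rho})-\widehat{\rho}=\ell\Lambda_{0}+\lambda_{w}-n_{w}\delta, \qquad \lambda_{w}\in P, \ n_{w} \in \BZ,
\]
and let $W^{\ell}$ be the set of $w$ with $\lambda_{w}\in P^{+}$.

\subsection{KR characters and fermionic forms}
Let $F_{a,j}\in R(G)$ be the character of the KR module of highest weight $j\vpi_{a}$, with $F_{a,0}=1$. We have $R(G)=\BZ[z_{1},\ldots,z_{r}]$, where $z_{a}=F_{a,1}$. We write $z^{\eta}=\prod_{a}z_{a}^{\eta_{a}}$. Then $F_{a,j}$ is $z_{a}^{j}$ plus an integer combination of monomials $z^{\eta}$ with $\eta<j\vpi_{a}$. By \cite{Nak,He}, these polynomials satisfy the \emph{$Q$-system}
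\begin{equation} \label{eq:Q}
F_{a,j}^{2}=F_{a,j-1}F_{a,j+1}+\prod_{b\ne a}\prod_{k\ge0}F_{b,k}^{N_{a,j}^{b,k}}, \qquad
N_{a,j}^{b,k}=-C_{ab}\max\Bigl(0,\,1-\Bigl|k-\frac{t_{b}j}{t_{a}}\Bigr|\Bigr),
\end{equation}
for $j\ge1$. It determines them recursively, in the order of increasing $j/t_{a}$.

Let $H=I\times\BZ_{>0}$. An element $x=(a,j)$ has \emph{color} $a$ and \emph{slope} $s_{x}=j/t_{a}$, and we put $\alpha_{x}^{\vee}=\alpha_{a}^{\vee}$, $\vpi_{x}^{\vee}=\vpi_{a}^{\vee}$. Set $H_{\ell}=\{x \in H \mid s_{x}\le\ell\}$. To finitely supported functions $\nu,m \colon H\to\BZ_{\ge0}$ we attach the piecewise linear path
\[
p(s)=\sum_{x\in H}\min(s,s_{x})\,\gamma_{x} \quad (s\ge0), \qquad \text{where } \gamma_{x}=\nu_{x}\vpi_{x}^{\vee}-m_{x}\alpha_{x}^{\vee},
\]
together with its \emph{vacancy numbers} and its \emph{energy}
\[
p_{x}=(p(s_{x}),\alpha_{x}^{\vee}), \qquad
E(\nu,m)=\frac12\int_{0}^{\infty}|p'(s)|^{2}\,ds=\frac12\sum_{x}(\gamma_{x},p(s_{x})).
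\]
We call $m$ \emph{admissible} for $\nu$ if $p_{x}\ge0$ for all $x$, and we call $p(\infty)$ its \emph{weight}.

\begin{defn}
For $\lambda\in P^{+}$, set
\[
M(\nu,\lambda;q)=\sum_{m}q^{E(\nu,m)-E(\nu,0)}\prod_{x \in H}\qbin{p_{x}+m_{x}}{m_{x}},
\]
where $m$ runs over the admissible functions of weight $\lambda$, and $\qbin{\cdot}{\cdot}\in\BZ[q]$ is the Gaussian binomial coefficient. Let $M_{\ell}(\nu,\lambda;q)$ be the part of this sum in which $m$ is supported in $H_{\ell}$. Put $\CF_{\nu}(q)=\sum_{\lambda}M(\nu,\lambda;q)\chi_{\lambda}$.
\end{defn}

Since $(\alpha_{a}^{\vee},\alpha_{b}^{\vee})\min(j/t_{a},k/t_{b})=(\alpha_{a},\alpha_{b})\min(t_{b}j,t_{a}k)$, the sums $M(\nu,\lambda;q)$ and $M_{\ell}(\nu,0;q)$ are the fermionic forms of \cite[\S4]{HKOTY}. Expanding the energy gives $\sum_{x}p_{x}m_{x}=E(\nu,0)-E(\nu,m)-E(0,m)$. Hence
\begin{equation} \label{eq:inverse}
M(\nu,\lambda;q^{-1})=\sum_{m}q^{E(0,m)}\prod_{x}\qbin{p_{x}+m_{x}}{m_{x}},
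\end{equation}
and likewise for $M_{\ell}$. For $\eta\in P^{+}$, we define $\nu^{\eta}$ by $\nu^{\eta}_{a,j}=\eta_{a}\delta_{j,1}$.

\begin{lem} \label{lem:boundary}
Let $\nu$ be supported in $H_{\ell}$, and let $m\colon H_{\ell}\to\BZ$ satisfy $m_{x}\ge0$ whenever $s_{x}<\ell$. If $p(\ell)=0$ and $p_{x}\ge0$ for all $x\in H_{\ell}$, then $m_{a,K_{a}}\ge0$ for all $a$.
\end{lem}
\begin{proof}
Fix $a$. Strictly between two consecutive multiples of $1/t_{a}$ in $[0,\ell]$, the path bends only at slopes $s_{x}$ with $x$ of color different from $a$. For such $x$ we have $(\gamma_{x},\alpha_{a}^{\vee})\ge0$, so $(p(s),\alpha_{a}^{\vee})$ is concave on this interval. It is nonnegative at both ends, and hence throughout. Thus $p(s)$ is dominant on $[0,\ell]$. As $p(\ell)=0$, the vector $-p'(\ell-)$ is dominant. Therefore
\[
\sum_{a}m_{a,K_{a}}\alpha_{a}^{\vee}=\sum_{a}\nu_{a,K_{a}}\vpi_{a}^{\vee}-p'(\ell-)
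\]
is dominant, and so its coefficients are nonnegative.
\end{proof}

\subsection{The fusion ring}
Let $P_{\ell}=\{\lambda\in P^{+}\mid(\lambda,\theta)\le\ell\}$. For $\mu\in P_{\ell}$, let $\tau_{\mu}$ be the element of the maximal torus with
\[
e^{\lambda}(\tau_{\mu})=\exp\bigl(2\pi\sqrt{-1}\,(\lambda,\mu+\rho)/(\ell+h^{\vee})\bigr) \qquad (\lambda\in P).
\]
It is regular. The ideal $I_{\ell}$ consists of the elements of $R(G)$ that vanish at every $\tau_{\mu}$. We use the following standard facts (see \cite{Be}). The $\chi_{\lambda}$ with $\lambda\in P_{\ell}$ form a $\BZ$-basis of $\Fus_{\ell}$ with nonnegative structure constants. The coefficient $\phi_{\ell}$ of $\chi_{0}$ is given by
\begin{equation} \label{eq:phi}
\phi_{\ell}(\chi_{\lambda})=\begin{cases}\sgn(w) & \text{if $\lambda=\lambda_{w}$ with $w\in W^{\ell}$,}\\ 0 & \text{otherwise.}\end{cases}
\end{equation}
For $\lambda,\mu\in P_{\ell}$ we have $\phi_{\ell}(\chi_{\lambda}\overline{\chi_{\mu}})=\delta_{\lambda,\mu}$, where $\overline{e^{\lambda}}=e^{-\lambda}$. Consequently,
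\begin{equation} \label{eq:radical}
I_{\ell}=\{f\in R(G)\mid\phi_{\ell}(fz^{\eta})=0\text{ for all }\eta\in P^{+}\}.
\end{equation}
The \emph{quantum dimension} $\dim_{\ell}f=f(\tau_{0})$ is real, and it is positive for $f=\chi_{\lambda}$ with $\lambda\in P_{\ell}$.

\section{The fermionic formula and the presentation of $\Fus_{\ell}$} \label{sec:main}

\begin{thm} \label{thm:main}
If $\nu$ is supported in $H_{\ell}$, then
\begin{equation} \label{eq:main}
M_{\ell}(\nu,0;q)=\sum_{w\in W^{\ell}}\sgn(w)\,q^{-n_{w}}M(\nu,\lambda_{w};q).
\end{equation}
In particular, $\phi_{\ell}(F^{\nu})=M_{\ell}(\nu,0;1)$.
\end{thm}

\begin{cor} \label{cor:XM}
Let $G$ be of type $A$, $B$, $C$, or $D$, and let $\nu$ be supported in $H_{\ell}$. Let $B$ be the tensor product of $\nu_{a,j}$ copies of the KR crystal $B^{a,j}$ for each $(a,j)$, with energy function $D$ normalized as in Appendix~\ref{sec:crystal}. Then
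\[
\sum_{b}q^{D(b)}=M_{\ell}(\nu,0;q),
\]
where $b$ runs over the elements of weight $0$ with $\varepsilon_{0}(b)\le\ell$ and $\varepsilon_{a}(b)=0$ for all $a\in I$.
\end{cor}

We set $U=\prod_{a}F_{a,K_{a}}$, and let $J$ be the ideal of $R(G)$ generated by the $F_{a,K_{a}+1}$, $a\in I$.

\begin{thm} \label{thm:presentation}
\begin{enu}
\item We have $I_{\ell}=J+(U^{2}-1)$. That is,
\[
\Fus_{\ell}\simeq\BZ[z_{1},\ldots,z_{r}]\big/\bigl(F_{1,K_{1}+1},\,\ldots,\,F_{r,K_{r}+1},\,U^{2}-1\bigr).
\]
\item The ideal $I_{\ell}$ can be generated by $r$ elements.
\end{enu}
\end{thm}

\begin{exm}
Let $G=\mathrm{Sp}_{4}(\BC)$ and $\ell=1$. Let $v$ and $s$ be the characters of dimensions $5$ and $4$. By \eqref{eq:Q}, we have $J=(v^{2}+v-s^{2},\,s^{3}-2sv)$ and $U=v(s^{2}-v)$. The zero scheme of $J$ consists of a triple point at the origin, on which $U$ vanishes, and the three points $(v,s)=(-1,0)$, $(1,\pm\sqrt2)$, at which $U=\pm1$. These three points are the characters of the Ising fusion ring.
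\end{exm}

\begin{thm} \label{thm:KNS}
Put $d_{a,j}=\dim_{\ell}F_{a,j}$. For every $a\in I$, the following hold.
\begin{enu}
\item $d_{a,j}>0$ for $0\le j\le K_{a}$, and $d_{a,K_{a}}=1$.
\item $d_{a,j}=d_{a,K_{a}-j}$ for $0\le j\le K_{a}$.
\item $d_{a,j}<d_{a,j+1}$ for $0\le j<\lfloor K_{a}/2\rfloor$.
\item $F_{a,j}\in I_{\ell}$, and hence $d_{a,j}=0$, for $K_{a}<j<K_{a}+t_{a}h^{\vee}$.
\end{enu}
\end{thm}

\section{Line bundles on semi-infinite flag manifolds} \label{sec:semi}

\subsection{Characters of line bundles and of Demazure modules}
We need three published results.

\begin{thm}[\cite{AK,DK1}] \label{thm:fusion}
The Feigin--Loktev fusion product of $\nu_{a,j}$ copies of the KR $\fg[t]$-module of highest weight $j\vpi_{a}$, over all $(a,j)$, has graded character $\CF_{\nu}(q^{-1})$. Here the cyclic vector has degree $0$. In particular, $\CF_{\nu}(1)=F^{\nu}$.
\end{thm}

\begin{thm}[\cite{FL}] \label{thm:Demazure}
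The KR module of highest weight $t_{a}\ell\vpi_{a}$ is the level $\ell$ affine Demazure module attached to $\vpi_{a}^{\vee}$. Let $\beta=\sum_{a}n_{a}\vpi_{a}^{\vee}\in Q^{\vee}$ with $n_{a}\ge0$. Then the fusion product of $n_{a}$ copies of this module, over all $a$, is isomorphic to the $\fg[t]$-submodule of $L(\ell\Lambda_{0})$ generated by the extremal vector of weight $\ell\Lambda_{0}+\ell\beta-\frac{\ell}{2}|\beta|^{2}\delta$.
\end{thm}

For $\eta\in P^{+}$, put $P_{\eta}=\CF_{\nu^{\eta}}(q^{-1})$ and $(q)_{\eta}=\prod_{a}\prod_{i=1}^{\eta_{a}}(1-q^{i})$. Let $\langle\cdot,\cdot\rangle_{0}$ be the $\BZ[\![q]\!]$-bilinear form on $R(G)[\![q]\!]$ for which the $\chi_{\lambda}$ are orthonormal, and set
\[
\langle f,g\rangle=\langle\Pi f,g\rangle_{0}, \qquad \Pi=\prod_{n\ge1}(1-q^{n})^{r}\prod_{\alpha\in\Delta}(1-q^{n}e^{\alpha}).
\]

\begin{thm}[\cite{FL,Nao,CI}] \label{thm:orthogonal}
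The polynomial $P_{\eta}$ is the graded character of the local Weyl module of highest weight $\eta$, and it is the Macdonald polynomial at $t=0$. We have $\langle P_{\eta},P_{\mu}\rangle=\delta_{\eta,\mu}\,(q)_{\eta}$.
\end{thm}

Up to dualization, $P_{\eta}/(q)_{\eta}$ is the character of the space of sections of the line bundle $\CO_{\bQG}(\eta)$; see \cite{BF,KaNS}.

\subsection{Line bundles and translations}
Let $\Bbbk=\BC[q^{\pm1/N_{0}}]$ with $N_{0}$ sufficiently divisible. On $\SL=P^{\vee}\oplus P$, consider the nondegenerate skew form
\[
\omega\bigl((\beta,\mu),(\beta',\mu')\bigr)=(\beta,\mu')-(\beta',\mu).
\]
Let $\BT$ be the $\Bbbk$-algebra with basis $X^{u}$, $u\in\SL$, and product $X^{u}X^{u'}=q^{\omega(u,u')/2}X^{u+u'}$. It acts on $V=\bigoplus_{\eta\in P}\Bbbk v_{\eta}$ by
\[
X^{(\beta,\mu)}v_{\eta}=q^{(\beta,\,\eta+\mu/2)}\,v_{\eta+\mu}.
\]
One should think of $v_{\eta}$ as the class of $\CO_{\bQG}(\eta)$, of $X^{(0,\mu)}$ as the tensor product with $\CO_{\bQG}(\mu)$, and of $X^{(\beta,0)}$ as a translation; compare \cite[\S4]{KN} and \cite{Kat}.

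We give $X^{(\beta,\mu)}$ and $v_{\mu}$ the degree $\mu$. Let $\widehat{\BT}$ and $\widehat{V}$ be the completions consisting of the formal sums of homogeneous elements whose degrees are bounded above by finitely many weights. Let $\widehat{V}_{a}\subset\widehat{V}$ be the subspace of sums that involve only $v_{\eta}$ with $\eta_{a}\ge0$, and put $V^{+}=\bigoplus_{\eta\in P^{+}}\Bbbk v_{\eta}$.

\subsection{Raising operators}
For $a\in I$ and $j\in\BZ$, define
\[
f_{a,j}=(\vpi_{a}^{\vee},j\vpi_{a}), \qquad g_{a,j}=(\alpha_{a}^{\vee},j\alpha_{a}).
\]
Then
\begin{equation} \label{eq:dual}
\omega(f_{b,k},g_{a,j})=\delta_{a,b}\,(j-k), \qquad g_{a,j}=2f_{a,j}-\sum_{b\ne a}\sum_{k}N_{a,j}^{b,k}f_{b,k} \quad (j \ge 0).
\end{equation}
Enumerate $H=\{x_{1},x_{2},\ldots\}$ so that the slopes increase weakly. Let $k_{a}(i)$ be the number of elements of color $a$ among $x_{1},\ldots,x_{i}$. The set
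\[
\CB_{i}=\{f_{a,k_{a}(i)},\ f_{a,k_{a}(i)+1}\mid a\in I\}
\]
is a basis of $\SL$. If $x_{i}=(a,j)$, then $\CB_{i}$ is obtained from $\CB_{i-1}$ by replacing $f_{a,j-1}$ with $f_{a,j+1}=2f_{a,j}-f_{a,j-1}$. In this case $k_{b}(i-1)\le t_{b}j/t_{a}\le k_{b}(i-1)+1$ for all $b$. Hence the second formula of \eqref{eq:dual} is the expansion of $g_{a,j}$ in $\CB_{i-1}$.

The next proposition is the quantum $Q$-system; its description by mutations is due to Di Francesco--Kedem \cite{DK2,DK3}.

\begin{prop} \label{prop:operators}
There are elements $\SQ_{a,j}\in\BT$ for $j\ge0$, and $X_{i}^{u}\in\widehat{\BT}$ for $i\ge0$ and $u\in\SL$, with $X_{0}^{u}=X^{u}$ and the following properties.
\begin{enu}
\item $X_{i}^{u}X_{i}^{u'}=q^{\omega(u,u')/2}X_{i}^{u+u'}$, and $X_{i}^{f_{a,j}}=\SQ_{a,j}$ for $f_{a,j}\in\CB_{i}$. Moreover, $X_{i}^{u}$ is $X^{u}$ plus terms of lower degree.
\item If $x_{i}=(a,j)$, then $\SQ_{a,j+1}=(1-X_{i-1}^{-g_{a,j}})\,X_{i-1}^{f_{a,j+1}}$.
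\item Every $\SQ_{b,j}$ preserves $\widehat{V}_{a}$, and so does $\SQ_{b,j}^{-1}$ if $b\ne a$. In particular, every $\SQ_{b,j}$ preserves $V^{+}$.
\end{enu}
\end{prop}
\begin{proof}
We use the quantum cluster algebras of \cite{BZ}. Choose a homomorphism $\kappa\colon\SL\to\Bbbk^{\times}$ with $\kappa(g_{a,j})=-q^{1/2}$ for all $a,j$; one that factors through $P^{\vee}$ will do. To the elements $f_{a,k}$ and $f_{a,k+1}$ of $\CB_{i}$, where $k=k_{a}(i)$, attach the exchange vectors $-g_{a,k+1}$ and $g_{a,k}$, respectively. By \eqref{eq:dual}, these vectors form the basis dual to $\CB_{i}$. They therefore define the unique exchange matrix that forms a compatible pair with $\omega$, with diagonal part the identity. We take as initial seed the toric frame $u\mapsto\kappa(u)X^{u}$ with the basis $\CB_{0}$.

Suppose that we have reached a seed with frame $\kappa(u)X_{i-1}^{u}$, basis $\CB_{i-1}$, and the exchange vectors above. Let $x_{i}=(a,j)$, and mutate at $f_{a,j-1}$. The positive part of $g_{a,j}$ in $\CB_{i-1}$ is $2f_{a,j}$. So the new cluster variable is $\kappa(f_{a,j+1})\SQ_{a,j+1}$, where
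\[
\SQ_{a,j+1}=X_{i-1}^{f_{a,j+1}}-q^{-1/2}X_{i-1}^{f_{a,j+1}-g_{a,j}}.
\]
This is the formula in (2). The new commutation matrix is the matrix of $\omega$ in $\CB_{i}$. Mutation preserves compatibility, so the new exchange vectors are the ones attached to $\CB_{i}$, and the induction continues.

By the quantum Laurent phenomenon \cite[Corollary~5.2]{BZ}, all $\SQ_{a,j}$ lie in $\BT$. The commutation and exchange relations are identities in $\BT$, and $X^{-g_{a,j}}$ has degree $-j\alpha_{a}<0$ for $j \ge 1$. By induction, $\SQ_{a,j}$ is $X^{f_{a,j}}$ plus terms of lower degree. It is thus invertible in $\widehat{\BT}$, and we may regard the $X_{i}^{u}$ as elements of $\widehat{\BT}$. This gives (1) and (2).

For (3), mutate the initial seed at $f_{a,1}$. Up to a unit, the new variable is
\[
\SQ_{a,-1}=X^{f_{a,-1}}\bigl(1-X^{(-\alpha_{a}^{\vee},0)}\bigr).
\]
It sends $v_{\eta}$ to a multiple of $(1-q^{-\eta_{a}})v_{\eta-\vpi_{a}}$, and so it preserves $\widehat{V}_{a}$. Let $\BT_{a}\subset\BT$ be the torus generated by the initial variables other than $\SQ_{a,1}$. It does not change the coordinate $\eta_{a}$. The element $\SQ_{b,j}$ lies both in $\BT$ and in the torus of the mutated seed. Its component of degree $n$ with respect to $\SQ_{a,1}$ therefore lies in $\BT_{a}\SQ_{a,1}^{n}$ if $n\ge0$, and in $\BT_{a}\SQ_{a,-1}^{-n}$ if $n<0$. Hence $\SQ_{b,j}$ preserves $\widehat{V}_{a}$. If $b\ne a$, then its leading term $X^{f_{b,j}}$ is invertible on $\widehat{V}_{a}$, and expanding $\SQ_{b,j}^{-1}$ as a geometric series shows that it preserves $\widehat{V}_{a}$ as well.
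\end{proof}

\section{Key relations} \label{sec:key}
We first prove \eqref{eq:main} for $\nu=\nu^{\eta}$, and then use the operators $\SQ_{a,j}$ to pass to an arbitrary $\nu$.

\subsection{``Base'' relation}

\begin{prop} \label{prop:spinon}
In $R(G)[\![q]\!]$, we have
\[
e^{-\ell\Lambda_{0}}\ch L(\ell\Lambda_{0})=\sum_{\eta\in P^{+}}M_{\ell}(\nu^{\eta},0;q^{-1})\,\frac{P_{\eta}}{(q)_{\eta}}.
\]
\end{prop}
\begin{proof}
Let $\nu_{a,K_{a}}=2N$ for all $a$, and let $\nu$ vanish elsewhere. Put $\beta=2N\sum_{a}\vpi_{a}^{\vee}\in Q^{\vee}$, so that $E(\nu,0)=\frac{\ell}{2}|\beta|^{2}$. The Demazure modules of Theorem~\ref{thm:Demazure} exhaust $L(\ell\Lambda_{0})$ as $N\to\infty$. By Theorem~\ref{thm:fusion}, the left-hand side is therefore the $q$-adic limit of
\begin{equation} \label{eq:limit}
q^{E(\nu,0)}\CF_{\nu}(q)=\sum_{m\text{ admissible}}q^{E(\nu,m)}\prod_{x}\qbin{p_{x}+m_{x}}{m_{x}}\,\chi_{p(\infty)}.
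\end{equation}

We cut the path of $m$ at $s=\ell$. The point $\eta=p(\ell)$ lies in $P^{+}$, because $\eta_{a}=p_{a,K_{a}}$. Define $m^{+}\colon H\to\BZ$ and $m^{-}\colon H_{\ell}\to\BZ$ by
\[
m^{+}_{a,j}=m_{a,K_{a}+j}, \qquad m^{-}_{a,j}=m_{a,K_{a}-j}\ \ (j<K_{a}), \qquad \sum_{a}m^{-}_{a,K_{a}}\alpha_{a}^{\vee}=p'(0+)\in Q^{\vee}.
\]
Then
\begin{equation} \label{eq:cut}
p(\ell\pm s)=\eta-\sum_{x}\min(s,s_{x})\,m_{x}^{\pm}\alpha_{x}^{\vee},
\end{equation}
where $s\ge0$, and $s\le\ell$ for the lower sign. Indeed, the two sides have the same value at $s=0$, the same bends, and the same final direction. The pairing of the right-hand side at $s=s_{x}$ with $\alpha_{x}^{\vee}$ is the vacancy number of $(\nu^{\eta},m^{\pm})$ at $x$. Hence $m^{+}$ is admissible for $\nu^{\eta}$, of weight $p(\infty)$. Since $p(0)=0$, Lemma~\ref{lem:boundary} shows that $m^{-}$ is nonnegative and admissible for $\nu^{\eta}$, of weight $0$.

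By \eqref{eq:cut}, we have $E(\nu,m)=E(0,m^{-})+E(0,m^{+})$. The binomial coefficients of $m^{-}$ at slope $\ell$ equal $1$. So the product in \eqref{eq:limit} is the product of the binomial coefficients of $m^{-}$, those of $m^{+}$, and
\begin{equation} \label{eq:middle}
\prod_{a}\qbin{\eta_{a}+m_{a,K_{a}}}{m_{a,K_{a}}}.
\end{equation}

Conversely, a triple $(\eta,m^{-},m^{+})$ with these admissibility properties determines $p$ by \eqref{eq:cut}. It then determines $m$, with
\[
\sum_{a}m_{a,K_{a}}\alpha_{a}^{\vee}=\beta-p'(\ell-)+p'(\ell+).
\]
These integers $m_{a,K_{a}}$ tend to $+\infty$ with $N$. Thus every triple occurs for large $N$, and \eqref{eq:middle} tends to $1/(q)_{\eta}$. Only finitely many triples have $E(0,m^{-})+E(0,m^{+})$ below a given bound, so we may pass to the limit term by term. By \eqref{eq:inverse}, the sum over $m^{-}$ is $M_{\ell}(\nu^{\eta},0;q^{-1})$, and the sum over $m^{+}$ is $P_{\eta}$.
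\end{proof}

\begin{cor} \label{cor:base}
Equation \eqref{eq:main} holds for $\nu=\nu^{\eta}$, for every $\eta\in P^{+}$.
\end{cor}
\begin{proof}
The Weyl--Kac formula reads
\[
\Pi\,e^{-\ell\Lambda_{0}}\ch L(\ell\Lambda_{0})=\sum_{w\in W^{\ell}}\sgn(w)\,q^{n_{w}}\chi_{\lambda_{w}}.
\]
Apply $\langle\cdot,P_{\eta}\rangle$ to Proposition~\ref{prop:spinon}. By Theorem~\ref{thm:orthogonal}, we get
\[
\sum_{w\in W^{\ell}}\sgn(w)\,q^{n_{w}}M(\nu^{\eta},\lambda_{w};q^{-1})=M_{\ell}(\nu^{\eta},0;q^{-1}).
\]
It remains to replace $q$ with $q^{-1}$.
\end{proof}

\subsection{The other relations}
Let $n=|H_{\ell}|$. Then $H_{\ell}=\{x_{1},\ldots,x_{n}\}$ and $k_{a}(n)=K_{a}$.

\begin{defn}
For $\lambda\in P^{+}$ and $v\in V^{+}$, let $\psi_{\ell,\lambda}(v)\in\Bbbk$ be the coefficient of $v_{-\rho}$ in $X_{n}^{(0,-\lambda-\rho)}v$. For $\nu$ supported in $H_{\ell}$, set
\[
v(\nu)=\SQ_{x_{n}}^{\nu_{x_{n}}}\cdots\SQ_{x_{2}}^{\nu_{x_{2}}}\SQ_{x_{1}}^{\nu_{x_{1}}}v_{0}\in V^{+}.
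\]
\end{defn}

The vector $v(\nu)$ does not change when $\ell$ is increased.

\begin{prop} \label{prop:constant}
If $\nu$ is supported in $H_{\ell}$, then $\psi_{\ell,\lambda}(v(\nu))=q^{E(\nu,0)}M_{\ell}(\nu,\lambda;q)$.
\end{prop}
\begin{proof}
We abbreviate $s_{x_{i}}$, $\nu_{x_{i}}$, $m_{x_{i}}$, $\gamma_{x_{i}}$ to $s_{i}$, $\nu_{i}$, $m_{i}$, $\gamma_{i}$.

\emph{Step 1: one mutation.} Let $x_{i}=(a,j)$. Put $Y=X_{i-1}^{-g_{a,j}}$ and $A=X_{i-1}^{f_{a,j+1}}$. Then $AY=qYA$ and $\SQ_{a,j+1}=(1-Y)A$. For an integer $c\ge0$, the $q$-binomial theorem gives
\[
\SQ_{a,j+1}^{-c-1}=A^{-c-1}\prod_{h=0}^{c}(1-q^{h}Y)^{-1}=A^{-c-1}\sum_{m\ge0}\qbin{c+m}{m}Y^{m}.
\]
By \eqref{eq:dual}, the coefficients of $f_{a,j+1}$ and $f_{a,j}$ in the expansion of $u\in\SL$ in $\CB_{i}$ are
\begin{equation} \label{eq:coefficients}
-\omega(u,g_{a,j}) \quad \text{and} \quad \omega(u,g_{a,j+1}).
\end{equation}
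The maps $u \mapsto X_{i}^{u}$ and $u \mapsto X_{i-1}^{u}$ agree on the span of $\CB_{i}\setminus\{f_{a,j+1}\}$, and $Y$ commutes with $\SQ_{a,j}$. So, if $\omega(u,g_{a,j})=c+1$ with $c\ge0$, then
\begin{equation} \label{eq:step}
X_{i}^{u}\,\SQ_{x_{i}}^{\nu_{i}}=\sum_{m_{i}\ge0}\qbin{c+m_{i}}{m_{i}}\,q^{\omega(u,y_{i})/2}\,X_{i-1}^{u+y_{i}},
\end{equation}
where $y_{i}=\nu_{i}f_{a,j}-m_{i}g_{a,j}=(\gamma_{i},s_{i}\gamma_{i})$.

\emph{Step 2: the exponents.} We apply \eqref{eq:step} for $i=n,n-1,\ldots,1$, starting from $u=(0,-\lambda-\rho)$. Once $m_{n},\ldots,m_{i+1}$ have been chosen, the exponent is $u_{i}=(0,-\lambda-\rho)+\sum_{h>i}y_{h}$. For any $\gamma$ and $s$, we have
\begin{equation} \label{eq:omega}
\omega\bigl(u_{i},(\gamma,s\gamma)\bigr)=\Bigl(\gamma,\ \rho+\lambda-\sum_{h>i}(s_{h}-s)\gamma_{h}\Bigr).
\end{equation}
Set $\pi(s)=\lambda-\sum_{h}\max(s_{h}-s,0)\gamma_{h}$ and $c_{i}=(\pi(s_{i}),\alpha_{x_{i}}^{\vee})$. For $s\ge s_{i}$, the value $\pi(s)$ depends only on the $m_{h}$ with $h>i$. By \eqref{eq:omega},
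\[
\omega(u_{i},g_{x_{i}})=c_{i}+1, \qquad \omega(u_{i},y_{i})=(\gamma_{i},\rho+\pi(s_{i})).
\]
Thus \eqref{eq:step} applies, with $c=c_{i}$, as long as $c_{i}\ge0$.

\emph{Step 3: the other terms do not contribute.} Suppose that $c_{h}\ge0$ for all $h>i$, but $c_{i}<0$. Write $x_{i}=(a,j)$. We have $j<K_{a}$, since otherwise $c_{i}=\lambda_{a}\ge0$. Hence $(a,j+1)=x_{i'}$ for some $i'$ with $i<i'\le n$. By \eqref{eq:omega},
\[
\omega(u_{i},g_{a,j+1})=1+c_{i'}+\sum_{h>i,\ s_{h}<s_{i'}}(s_{i'}-s_{h})(\alpha_{a}^{\vee},\gamma_{h}).
\]
The $x_{h}$ in this sum have colors different from $a$, so the right-hand side is positive. Also, $-\omega(u_{i},g_{a,j})=-c_{i}-1\ge0$. By \eqref{eq:coefficients}, the monomial $X_{i}^{u_{i}}$ contains $\SQ_{a,j}$ and $\SQ_{a,j+1}$ with nonnegative exponents. Proposition~\ref{prop:operators}\,(3) now gives
\[
X_{i}^{u_{i}}\SQ_{x_{i}}^{\nu_{i}}\cdots\SQ_{x_{1}}^{\nu_{1}}v_{0}\in\widehat{V}_{a}.
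\]
The coefficient of $v_{-\rho}$ in this vector is $0$, and we discard the term.

\emph{Step 4: the sum.} We are left with the sum, over all $m$ with $c_{i}\ge0$ for every $i$, of
\[
q^{\frac12\sum_{i}(\gamma_{i},\,\rho+\pi(s_{i}))}\prod_{i}\qbin{c_{i}+m_{i}}{m_{i}}\;X^{u_{0}}v_{0},
\qquad u_{0}=\Bigl(\sum_{i}\gamma_{i},\ -\rho-\pi(0)\Bigr).
\]
The coefficient of $v_{-\rho}$ in $X^{u_{0}}v_{0}$ is $q^{-\frac12\sum_{i}(\gamma_{i},\rho)}$ if $\pi(0)=0$, and is $0$ otherwise. The condition $\pi(0)=0$ says that $m$ has weight $\lambda$. In that case $\pi=p$ and $c_{i}=p_{x_{i}}$, and the total exponent of $q$ is $\frac12\sum_{i}(\gamma_{i},p(s_{i}))=E(\nu,m)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Since $\SQ_{a,1}=X^{f_{a,1}}$, the vector $v(\nu^{\eta})$ is a power of $q$ times $v_{\eta}$. So the $v(\nu^{\eta})$ form a basis of $V^{+}$. Write $v(\nu)=\sum_{\eta}b_{\eta}\,v(\nu^{\eta})$, a finite sum, and set $b'_{\eta}=q^{E(\nu^{\eta},0)-E(\nu,0)}b_{\eta}$. Applying Proposition~\ref{prop:constant} at a level $\ell'\ge\ell$, we obtain
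\[
M_{\ell'}(\nu,\lambda;q)=\sum_{\eta}b'_{\eta}\,M_{\ell'}(\nu^{\eta},\lambda;q) \qquad (\lambda\in P^{+}).
\]
The coefficients $b'_{\eta}$ depend neither on $\ell'$ nor on $\lambda$. For large $\ell'$, this is the same identity for the unrestricted forms. Hence both sides of \eqref{eq:main} for $\nu$ are the same linear combination of the corresponding sides for the $\nu^{\eta}$, and \eqref{eq:main} follows from Corollary~\ref{cor:base}. The last assertion of the theorem follows from \eqref{eq:phi} and Theorem~\ref{thm:fusion}. \qed

\section{Borel-type presentation} \label{sec:Borel}

\subsection{Some relations in $\Fus_{\ell}$}

\begin{lem} \label{lem:current}
If $\beta=\sum_{a}n_{a}\vpi_{a}^{\vee}\in Q^{\vee}$ with $n_{a}\in\BZ_{\ge0}$, then $\prod_{a}F_{a,K_{a}}^{n_{a}}-1\in I_{\ell}$. In particular, $U^{2}-1\in I_{\ell}$.
\end{lem}
\begin{proof}
Write $\beta=\sum_{a}b_{a}\alpha_{a}^{\vee}$. Adding $n_{a}$ to $\nu_{a,K_{a}}$ and $b_{a}$ to $m_{a,K_{a}}$, for all $a$, does not change the path $p$. By Lemma~\ref{lem:boundary}, this is a bijection between the admissible functions of weight $0$ supported in $H_{\ell}$ for the old $\nu$ and those for the new one. The binomial coefficients at slope $\ell$ equal $1$, so $M_{\ell}(\nu,0;1)$ does not change. Take $\nu=\nu^{\eta}$, and apply Theorem~\ref{thm:main} and \eqref{eq:radical}. For the last assertion, note that $2\sum_{a}\vpi_{a}^{\vee}\in Q^{\vee}$.
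\end{proof}

For $f\in R(G)$, expand $f/\prod_{a}F_{a,K_{a}+1}$ as a series in the monomials $z^{\eta}$, $\eta\in P$, in the direction of decreasing $\eta$. Let $\Res(f)\in\BZ$ be the coefficient of $z^{-\rho}=(z_{1}\cdots z_{r})^{-1}$.

\begin{prop} \label{prop:residue}
We have $\phi_{\ell}(f)=\Res(Uf)$ for all $f\in R(G)$.
\end{prop}
\begin{proof}
Specialize $q^{1/N_{0}}$ to $1$, and identify $v_{\eta}$ with $z^{\eta}$. Then $X^{(\beta,\mu)}$ acts as multiplication by $z^{\mu}$. By \eqref{eq:dual}, the recursion in Proposition~\ref{prop:operators}\,(2) becomes \eqref{eq:Q}. So $\SQ_{a,j}$ acts as multiplication by $F_{a,j}$. Since $(0,-\rho)=\sum_{a}(f_{a,K_{a}}-f_{a,K_{a}+1})$, the functional $\psi_{\ell,0}$ becomes $f\mapsto\Res(Uf)$. By Proposition~\ref{prop:constant} and Theorem~\ref{thm:main}, its value at $z^{\eta}$ is $M_{\ell}(\nu^{\eta},0;1)=\phi_{\ell}(z^{\eta})$.
\end{proof}

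\subsection{Completeness of the relations}

\begin{lem} \label{lem:perfect}
An element $f\in R(G)$ lies in $J$ if and only if $\Res(fg)=0$ for all $g\in R(G)$.
\end{lem}
\begin{proof}
For $b\ne a$, the leading monomial of $F_{b,K_{b}+1}$ does not involve $z_{a}$. So the expansion of $F_{b,K_{b}+1}^{-1}$ contains no negative power of $z_{a}$. It follows that $\Res$ vanishes on the multiples of $F_{a,K_{a}+1}$, and hence on $J$.

By induction on the dominance order, $R(G)/J$ is spanned by the $z^{\eta}$ with $0\le\eta_{a}\le K_{a}$ for all $a$. Put $\sigma=\sum_{a}K_{a}\vpi_{a}$. For two such weights $\eta$ and $\mu$, the number $\Res(z^{\eta}z^{\sigma-\mu})$ is the coefficient of $z^{-\rho}$ in a series with leading term $z^{\eta-\mu-\rho}$. It is $1$ if $\eta=\mu$, and it is $0$ unless $\eta\ge\mu$. This matrix is unitriangular, so the pairing $\Res(fg)$ on $R(G)/J$ is nondegenerate.
\end{proof}

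\begin{proof}[Proof of Theorem~\ref{thm:presentation}\,\textup{(1)}]
By \eqref{eq:radical}, Proposition~\ref{prop:residue}, and Lemma~\ref{lem:perfect},
\begin{equation} \label{eq:colon}
I_{\ell}=\{f\in R(G)\mid Uf\in J\}.
\end{equation}
In particular, $J\subset I_{\ell}$, and $U^{2}-1\in I_{\ell}$ by Lemma~\ref{lem:current}. Conversely, if $f\in I_{\ell}$, then $f=U\cdot Uf-(U^{2}-1)f$ lies in $J+(U^{2}-1)$.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thm:presentation}}
We use the following theorem, in which $\mu(\cdot)$ denotes the minimal number of generators.

\begin{thm}[Mandal \cite{Man}] \label{thm:Mandal}
Let $A$ be a commutative Noetherian ring, and let $\mathfrak{a}\subset A[z]$ be an ideal containing a monic polynomial. If $\mu(\mathfrak{a}/\mathfrak{a}^{2})\ge\dim(A[z]/\mathfrak{a})+2$, then $\mu(\mathfrak{a})=\mu(\mathfrak{a}/\mathfrak{a}^{2})$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:presentation}\,\textup{(2)}]
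Put $e=1-U^{2}\in I_{\ell}$. By \eqref{eq:colon}, we have $e-e^{2}=U^{2}e\in J$, and so $I_{\ell}=J+I_{\ell}^{2}$. The ring $\Fus_{\ell}$ is finite and free over $\BZ$. It therefore has dimension $1$, the ideal $I_{\ell}$ has height $r$, and $I_{\ell}$ contains a monic polynomial in $z_{r}$. Hence $\mu(I_{\ell}/I_{\ell}^{2})=r$, and Theorem~\ref{thm:Mandal} settles the case $r\ge3$.

If $r=1$, then $U^{2}-1\in J$ by \eqref{eq:Q}. Let $r=2$, a case also covered by \cite{An}. At every prime containing $I_{\ell}$, the element $U$ is a unit, so $I_{\ell}$ agrees there with $J$ and is generated by a regular sequence. Thus $I_{\ell}$ has projective dimension $1$, the module $I_{\ell}/I_{\ell}^{2}$ is free of rank $2$, and $\Ext^{1}(I_{\ell},R(G))\simeq\Fus_{\ell}$ is cyclic. By Serre's lemma, a generator of this module defines an extension of $I_{\ell}$ by $R(G)$ whose middle term is projective of rank $2$. This term is free by the Quillen--Suslin theorem (see \cite{Lam} for both results).
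\end{proof}

\section{Quantum dimensions} \label{sec:qdim}
We prove parts (1)--(3) of Theorem~\ref{thm:KNS}. Part (4) is independent of them and is proved in Appendix~\ref{sec:vanishing}.

\begin{lem} \label{lem:PF}
If $f\in R(G)$ satisfies $\phi_{\ell}(fz^{\eta})\ge0$ for all $\eta\in P^{+}$, then $\dim_{\ell}f\ge0$.
\end{lem}
\begin{proof}
Let $\Gamma=\sum_{\eta\in P_{\ell}}z^{\eta}$. A dominant weight below an element of $P_{\ell}$ lies in $P_{\ell}$. Hence $\Gamma$ is a combination of all the $\chi_{\lambda}$, $\lambda\in P_{\ell}$, with positive coefficients. The matrix of multiplication by $\Gamma$ on $\Fus_{\ell}$ therefore has positive entries, and $\dim_{\ell}$ is a positive left eigenvector of it. By the Perron--Frobenius theorem, $f\Gamma^{k}/(\dim_{\ell}\Gamma)^{k}$ converges to $(\dim_{\ell}f)\,\xi$ as $k \to \infty$, where $\xi$ is a fixed vector with positive coordinates. Now apply $\phi_{\ell}$.
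\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KNS}\,\textup{(1)--(3)}]
By Theorem~\ref{thm:main} and Lemma~\ref{lem:PF}, we have $d_{a,j}\ge0$ for $j\le K_{a}$. By Lemma~\ref{lem:current}, $d_{a,K_{a}}$ is a root of unity, and so it equals $1$.

Let $0<j<K_{a}$. Replace one factor $F_{a,K_{a}}$ of a product $F^{\nu}$ with $F_{a,j}F_{a,K_{a}-j}$. The weight of each $m$ stays the same. No vacancy number decreases, since $\min(i,j)+\min(i,K_{a}-j)\ge\min(i,K_{a})$. So $M_{\ell}(\nu,0;1)$ does not decrease. Lemma~\ref{lem:PF}, applied to $F_{a,j}F_{a,K_{a}-j}-F_{a,K_{a}}$, gives $d_{a,j}d_{a,K_{a}-j}\ge1$. Part (1) follows.

Both $d_{a,j}$ and $d'_{a,j}=d_{a,K_{a}-j}$ are positive solutions of \eqref{eq:Q} for $0<j<K_{a}$, with boundary values $1$. Put $w_{a}=(\vpi_{a}^{\vee},\rho)>0$. Then $\sum_{b\ne a}\sum_{k}N_{a,j}^{b,k}w_{b}=2w_{a}-1$. Let $c$ be the maximum of $w_{a}^{-1}\log(d_{a,j}/d'_{a,j})$ over all $a$ and $0\le j\le K_{a}$. If $c>0$, then it is attained at some $(a,j)$ with $0<j<K_{a}$, and \eqref{eq:Q} gives
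\[
e^{2cw_{a}}(d'_{a,j})^{2}=d_{a,j}^{2}\le e^{2cw_{a}}d'_{a,j-1}d'_{a,j+1}+e^{c(2w_{a}-1)}\prod_{b,k}(d'_{b,k})^{N_{a,j}^{b,k}}<e^{2cw_{a}}(d'_{a,j})^{2}.
\]
This is impossible. Hence $d_{a,j}\le d_{a,K_{a}-j}$ for all $j$, which proves (2).

By \eqref{eq:Q} and (1), the ratios $d_{a,j+1}/d_{a,j}$ for $0\le j<K_{a}$ are strictly decreasing. By (2), the ratios at $j$ and $K_{a}-1-j$ are inverse to each other. So the ratio exceeds $1$ when $j<K_{a}-1-j$, which is (3).
\end{proof}

\appendix
\section*{Appendices}

\section{Proof of Corollary~\ref{cor:XM}} \label{sec:crystal}
Type $A$ is covered by \cite{SS}, so we assume $r\ge2$. We use the following known properties of $B$. The first one fixes the sign and the additive normalization of $D$.
\begin{enumerate}[label=\textup{(E\arabic*)}]
\item $D$ is constant on classical components, and $\sum_{b\in B}q^{D(b)}e^{\wt b}=\CF_{\nu}(q)$ \cite{OSS}.
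\item If $\varepsilon_{0}(b)>\ell$, then $D(e_{0}b)=D(b)-1$ \cite[\S7]{ST}.
\item $B(\ell\Lambda_{0})\otimes B$ is a disjoint union of highest weight crystals \cite{KMN}.
\end{enumerate}
The argument, which follows \cite{KMOTU}, applies in any type in which $B$ exists and has these properties.

Let $u$ be the highest weight element of $B(\ell\Lambda_{0})$. The highest weight elements in (E3) are the $u\otimes b$ with $\varepsilon_{i}(b)\le\ell\delta_{i,0}$ for all $i$; call such $b$ \emph{restricted}. Give $u\otimes b$, for restricted $b$, the affine weight
\begin{equation} \label{eq:affine_weight}
\ell\Lambda_{0}+\wt b-D(b)\delta,
\end{equation}
and extend the affine weight to its component. The set $u\otimes B$ is stable under the $e_{i}$, and $e_{0}(u\otimes b)\ne0$ only if $\varepsilon_{0}(b)>\ell$. By (E1) and (E2), formula \eqref{eq:affine_weight} therefore holds for every $b\in B$. Hence $\ch(u\otimes B)=e^{\ell\Lambda_{0}}\CF_{\nu}(q)$.

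For $\Lambda$ of level $\ell$, set $\Phi(e^{\Lambda})=\sgn(w)q^{k}$ if $w(\Lambda+\widehat{\rho})=\ell\Lambda_{0}+\widehat{\rho}-k\delta$ for some $w\in W_{\af}$ and $k$. Otherwise set $\Phi(e^{\Lambda})=0$. Then $\Phi\circ\mathsf{D}_{i}=\Phi$ for every affine Demazure operator $\mathsf{D}_{i}$. It follows that $\Phi(\ch(u\otimes B))$ is the right-hand side of \eqref{eq:main}.

Let $B_{y}\subset B(\ell\Lambda_{0})$, $y\in W_{\af}$, be the Demazure crystals. By \cite{Kas}, $B_{y}$ meets an $i$-string in the empty set, in its top element, or in the whole string. If $s_{i}y>y$, then $B_{s_{i}y}$ is the union of the $i$-strings that meet $B_{y}$. By the tensor product rule, the sets $B_{y}\otimes B$ have the same two properties. Hence $\ch(B_{s_{i}y}\otimes B)=\mathsf{D}_{i}\ch(B_{y}\otimes B)$, and $\Phi(\ch(B_{y}\otimes B))$ is independent of $y$.

Consider a component $B(\Lambda')$. Its weights satisfy $|\Lambda|^{2}\le|\Lambda'|^{2}$, while the power of $q$ in $\Phi(e^{\Lambda})$ determines $|\Lambda+\widehat{\rho}|^{2}$. So a given power of $q$ receives contributions from only finitely many elements of $B(\Lambda')$. These elements lie in $B_{y}\otimes B$ for large $y$, and they also lie in a Demazure subcrystal of $B(\Lambda')$. On the character of such a subcrystal, $\Phi$ takes the value $\Phi(e^{\Lambda'})$. Summing over the components, we obtain
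\[
\Phi(\ch(u\otimes B))=\sum_{b\text{ restricted}}\Phi\bigl(e^{\ell\Lambda_{0}+\wt b-D(b)\delta}\bigr)=\sum_{b\text{ restricted},\ \wt b=0}q^{D(b)}.
\]
The corollary now follows from Theorem~\ref{thm:main}. \qed

\section{Proof of Theorem~\ref{thm:KNS}\,(4)} \label{sec:vanishing}
Let $Z$ be the Schubert variety attached to $\vpi_{a}^{\vee}$ in the affine Grassmannian of the adjoint group, and let $\CL$ be the ample line bundle of level one. The variety $Z$ is normal and Cohen--Macaulay, with rational singularities. For $k\ge0$, the bundle $\CL^{k}$ has no higher cohomology on $Z$, and its sections are dual to the Demazure module of level $k$ \cite[Chapter~8]{Ku}. Put
\[
\Xi_{k}=\sum_{i}(-1)^{i}\ch H^{i}(Z,\CL^{k})^{*} \qquad (k\in\BZ).
\]
By Theorem~\ref{thm:Demazure}, we have $\Xi_{k}=F_{a,t_{a}k}$ for $k\ge0$.

The dense orbit in $Z$ is an affine bundle over a partial flag manifold, and its complement has codimension at least $2$. Its canonical bundle is $\CL^{-h^{\vee}}$, because $\sum_{\alpha>0}(\beta,\alpha)\alpha=h^{\vee}\beta$ for all $\beta$. So the dualizing sheaf of $Z$ is $\CL^{-h^{\vee}}$. For $-h^{\vee}<k<0$, Kodaira vanishing kills $H^{i}(Z,\CL^{k})$ for $i<\dim Z$. The top cohomology is dual to $H^{0}(Z,\CL^{-h^{\vee}-k})=0$. Hence $\Xi_{k}=0$ in this range.

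The localization formula on a Bott--Samelson resolution of $Z$ gives a finite sum
\[
\Xi_{k}=\sum_{\beta\in\vpi_{a}^{\vee}+Q^{\vee}}c_{\beta}\,e^{k\beta} \qquad (k\in\BZ).
\]
Here the $c_{\beta}$ are rational functions independent of $k$, whose denominators are products of factors $1-e^{\alpha}$ with $\alpha\in\Delta$. Fix $\mu\in P_{\ell}$. The $c_{\beta}$ are regular at $\tau_{\mu}$, and $e^{(\ell+h^{\vee})\beta}(\tau_{\mu})$ is the same for all $\beta$ in the coset. So $\Xi_{k}(\tau_{\mu})$ is a multiple of $\Xi_{k-\ell-h^{\vee}}(\tau_{\mu})$. Therefore
\begin{equation} \label{eq:multiples}
F_{a,t_{a}k}(\tau_{\mu})=0 \qquad \text{for all $a\in I$ and } \ell<k<\ell+h^{\vee}.
\end{equation}

Every $j$ with $K_{a}<j<K_{a}+t_{a}h^{\vee}$ satisfies $|j-t_{a}k|<t_{a}$ for some $k$ as in \eqref{eq:multiples}. Fix $k$. We show that $F_{a,j}(\tau_{\mu})=0$ by induction on $|j-t_{a}k|$, and then on the distance from $a$ to the set of long nodes. We may assume that $j\ne t_{a}k$, so that $a$ is short. One of $F_{a,j\pm1}$ vanishes at $\tau_{\mu}$ by induction. Let $b$ be the neighbor of $a$ in the direction of the long nodes. The product in \eqref{eq:Q} contains $F_{b,k}$ if $b$ is long, and $F_{b,j}$ if $b$ is short. This factor vanishes at $\tau_{\mu}$ as well. Hence $F_{a,j}(\tau_{\mu})^{2}=0$. As $\mu$ was arbitrary, $F_{a,j}\in I_{\ell}$. \qed

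\begin{thebibliography}{KMOTU}
\bibitem[An]{An} T.B.~Andersen, Rank 2 fusion rings are complete intersections, preprint.
\bibitem[AS]{AS} H.H.~Andersen and C.~Stroppel, Fusion rings for quantum groups, \textit{Algebr. Represent. Theory} \textbf{17} (2014), 1869--1888.
\bibitem[AK]{AK} E.~Ardonne and R.~Kedem, Fusion products of Kirillov--Reshetikhin modules and fermionic multiplicity formulas, \textit{J. Algebra} \textbf{308} (2007), 270--294.
\bibitem[Be]{Be} A.~Beauville, Conformal blocks, fusion rules and the Verlinde formula, \textit{Israel Math. Conf. Proc.} \textbf{9} (1996), 75--96.
\bibitem[BZ]{BZ} A.~Berenstein and A.~Zelevinsky, Quantum cluster algebras, \textit{Adv. Math.} \textbf{195} (2005), 405--455.
\bibitem[BR]{BR} P.~Bouwknegt and D.~Ridout, Presentations of Wess--Zumino--Witten fusion rings, \textit{Rev. Math. Phys.} \textbf{18} (2006), 201--232.
\bibitem[BK]{BK} A.~Boysal and S.~Kumar, A conjectural presentation of fusion algebras, \textit{Adv. Stud. Pure Math.} \textbf{54} (2009), 95--107.
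\bibitem[BF]{BF} A.~Braverman and M.~Finkelberg, Weyl modules and $q$-Whittaker functions, \textit{Math. Ann.} \textbf{359} (2014), 45--59.
\bibitem[CI]{CI} V.~Chari and B.~Ion, BGG reciprocity for current algebras, \textit{Compos. Math.} \textbf{151} (2015), 1265--1287.
\bibitem[DK1]{DK1} P.~Di~Francesco and R.~Kedem, Proof of the combinatorial Kirillov--Reshetikhin conjecture, \textit{Int. Math. Res. Not.} (2008), Art. ID rnn006.
\bibitem[DK2]{DK2} P.~Di~Francesco and R.~Kedem, $Q$-systems as cluster algebras II, \textit{Lett. Math. Phys.} \textbf{89} (2009), 183--216.
\bibitem[DK3]{DK3} P.~Di~Francesco and R.~Kedem, Quantum cluster algebras and fusion products, \textit{Int. Math. Res. Not.} (2014), 2593--2642.
\bibitem[Do1]{Do1} C.L.~Douglas, On the structure of the fusion ideal, \textit{Comm. Math. Phys.} \textbf{290} (2009), 335--355.
\bibitem[Do2]{Do2} C.L.~Douglas, Fusion rings of loop group representations, \textit{Comm. Math. Phys.} \textbf{319} (2013), 395--423.
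\bibitem[FL]{FL} G.~Fourier and P.~Littelmann, Weyl modules, Demazure modules, KR-modules, crystals, fusion products and limit constructions, \textit{Adv. Math.} \textbf{211} (2007), 566--593.
\bibitem[Ge]{Ge} D.~Gepner, Fusion rings and geometry, \textit{Comm. Math. Phys.} \textbf{141} (1991), 381--411.
\bibitem[Gl]{Gl} A.-S.~Gleitz, On the KNS conjecture in type $E$, \textit{Ann. Comb.} \textbf{18} (2014), 617--643.
\bibitem[HKOTY]{HKOTY} G.~Hatayama, A.~Kuniba, M.~Okado, T.~Takagi, and Y.~Yamada, Remarks on fermionic formula, \textit{Contemp. Math.} \textbf{248} (1999), 243--291.
\bibitem[He]{He} D.~Hernandez, The Kirillov--Reshetikhin conjecture and solutions of $T$-systems, \textit{J. Reine Angew. Math.} \textbf{596} (2006), 63--87.
\bibitem[KMN]{KMN} S.-J.~Kang, M.~Kashiwara, K.C.~Misra, T.~Miwa, T.~Nakashima, and A.~Nakayashiki, Affine crystals and vertex models, \textit{Internat. J. Modern Phys. A} \textbf{7} (1992), Suppl.~1A, 449--484.
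\bibitem[Kas]{Kas} M.~Kashiwara, The crystal base and Littelmann's refined Demazure character formula, \textit{Duke Math. J.} \textbf{71} (1993), 839--858.
\bibitem[Kat]{Kat} S.~Kato, Darboux coordinates on the BFM spaces, arXiv:2008.01310.
\bibitem[KL]{KL} S.~Kato and S.~Loktev, A Weyl module stratification of integrable representations, \textit{Comm. Math. Phys.} \textbf{368} (2019), 113--141.
\bibitem[KaNS]{KaNS} S.~Kato, S.~Naito, and D.~Sagaki, Equivariant $K$-theory of semi-infinite flag manifolds and the Pieri--Chevalley formula, \textit{Duke Math. J.} \textbf{169} (2020), 2421--2500.
\bibitem[Ki]{Ki} A.N.~Kirillov, Identities for the Rogers dilogarithm function connected with simple Lie algebras, \textit{J. Soviet Math.} \textbf{47} (1989), 2450--2459.
\bibitem[KN]{KN} T.~Kouno and S.~Naito, Borel-type presentation of the torus-equivariant quantum $K$-ring of flag manifolds of type $C$, \textit{Forum Math. Sigma} \textbf{13} (2025), Paper No. e198.
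\bibitem[Ku]{Ku} S.~Kumar, \textit{Kac--Moody Groups, their Flag Varieties and Representation Theory}, Progr. Math. 204, Birkh\"auser, 2002.
\bibitem[KMOTU]{KMOTU} A.~Kuniba, K.C.~Misra, M.~Okado, T.~Takagi, and J.~Uchiyama, Characters of Demazure modules and solvable lattice models, \textit{Nuclear Phys. B} \textbf{510} (1998), 555--576.
\bibitem[KNS]{KNS} A.~Kuniba, T.~Nakanishi, and J.~Suzuki, $T$-systems and $Y$-systems in integrable systems, \textit{J. Phys. A} \textbf{44} (2011), 103001.
\bibitem[Lam]{Lam} T.Y.~Lam, \textit{Serre's Problem on Projective Modules}, Springer, 2006.
\bibitem[Le]{Le} C.-h.~Lee, Positivity and periodicity of $Q$-systems in the WZW fusion ring, \textit{Adv. Math.} \textbf{311} (2017), 532--568.
\bibitem[Lin]{Lin} M.S.~Lin, Quantum $Q$-systems and fermionic sums: the non-simply laced case, \textit{Int. Math. Res. Not.} (2021), 805--854.
\bibitem[Man]{Man} S.~Mandal, On efficient generation of ideals, \textit{Invent. Math.} \textbf{69} (1982), 59--67.
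\bibitem[Nak]{Nak} H.~Nakajima, $t$-analogs of $q$-characters of Kirillov--Reshetikhin modules of quantum affine algebras, \textit{Represent. Theory} \textbf{7} (2003), 259--274.
\bibitem[Nao]{Nao} K.~Naoi, Weyl modules, Demazure modules and finite-dimensional representations of non-simply laced type, \textit{Adv. Math.} \textbf{229} (2012), 875--934.
\bibitem[OSS]{OSS} M.~Okado, A.~Schilling, and T.~Scrimshaw, Rigged configuration bijection and proof of the $X=M$ conjecture for all nonexceptional affine types, \textit{J. Algebra} \textbf{516} (2018), 1--37.
\bibitem[SS]{SS} A.~Schilling and M.~Shimozono, Fermionic formulas for level-restricted generalized Kostka polynomials and coset branching functions, \textit{Comm. Math. Phys.} \textbf{220} (2001), 105--164.
\bibitem[ST]{ST} A.~Schilling and P.~Tingley, Demazure crystals, Kirillov--Reshetikhin crystals, and the energy function, \textit{Electron. J. Combin.} \textbf{19} (2012), no.~2, Paper 4.
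\end{thebibliography}
\end{document}
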